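# Regularity and reducibility of commuting analytic quasi-periodic cocycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A_1,\dots,A_k$ be commuting analytic linear cocycles over translations of $\mathbb T^d$. We introduce a Diophantine condition on the translations, of full measure for all $k\ge2$ and $d\ge1$, under which the Oseledets splitting is always analytic and the Lyapunov exponents are attained uniformly. Thus non-uniform hyperbolicity cannot occur. The cocycles are not assumed to be generic or close to constants. The condition quantifies the absence of rank-one factors, and every minimal action with such a factor carries a counterexample. We deduce a Floquet theorem for cocycles with simple Lyapunov spectrum. On the circle no Diophantine condition is needed, and we also obtain almost reducibility.

*Mathematics Subject Classification (2020).* Primary 37C55; Secondary 37C85, 37D25, 34D09.

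*Key words and phrases.* Commuting cocycles, simultaneous small divisors, Oseledets splitting, reducibility, semialgebraic sets.

## 1. Introduction

A central problem about linear systems with quasi-periodic coefficients is to decide how much of Floquet theory holds for them. In discrete time such a system is a *cocycle*
$$(x,v)\mapsto(x+\alpha,A(x)v),\qquad x\in\mathbb T^d=\mathbb R^d/\mathbb Z^d,\quad v\in\mathbb C^m .$$
For almost every $x$, Oseledets' theorem splits $\mathbb C^m$ according to the exponential growth rates of orbits. One first asks whether this splitting is continuous, with rates uniform in $x$. One then asks whether the cocycle is *reducible*, that is, conjugate to a constant one.

For a single cocycle the first step already fails. Erugin asked whether every quasi-periodic linear system is Lyapunov regular, and Millionshchikov [Mi] gave a counterexample. Herman [H] found analytic non-uniformly hyperbolic cocycles over every irrational rotation. Walters [W] asked whether non-uniform continuous cocycles exist over every non-atomic uniquely ergodic system, and Avila and Damanik [AD] showed that they do.

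Positive results have therefore required hypotheses on the cocycle. The reducibility theorem of Johnson and Sell [JS] assumes a full set of exponential dichotomies. For $d=1$, Avila, Jitomirskaya and Sadel [AJS], building on [A], proved that the Oseledets splitting is dominated or trivial for an open dense set of complex analytic cocycles. For $d\ge2$ even this is false: Duarte and Klein [DK1] found entire homotopy classes without domination.

The same problem can be posed for several commuting cocycles. Given $\alpha=(\alpha_1,\dots,\alpha_k)\in(\mathbb R^d)^k$, let $g\in\mathbb Z^k$ act on $\mathbb T^d$ by translation by $\alpha g=\sum g_i\alpha_i$. An *analytic cocycle over $\alpha$* consists of real analytic maps $A_i\colon\mathbb T^d\to GL(m,\mathbb C)$ such that
$$A_i(x+\alpha_j)A_j(x)=A_j(x+\alpha_i)A_i(x).$$
They generate matrices $A(g,x)$ with $A(e_i,x)=A_i(x)$ and $A(g+g',x)=A(g,x+\alpha g')A(g',x)$.

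Commutation is known to weaken the effect of small divisors. This was shown by Moser [Mo] and by Fayad and Khanin [FK] for circle diffeomorphisms; see [R] for holomorphic germs. It also forces cocycle rigidity over the standard higher rank Anosov actions [KS]. This leads to three questions, to which we know no earlier answers.

> (Q1) *Over which translation actions does every analytic cocycle have a continuous Oseledets splitting with uniform rates?*
>
> (Q2) *Is there a Floquet theorem for commuting cocycles that assumes neither smallness nor exponential dichotomies?*
>
> (Q3) *What holds on the circle when no Diophantine condition is imposed?*

To state our results we need two definitions. The name in the first is borrowed from [BPS]. Throughout, $|\cdot|$ is the maximum norm on real vectors, $\|\cdot\|$ is the Hermitian or operator norm, and $e(t)=e^{2\pi it}$.

**Definition 1.1.** A cocycle over $\alpha$ is *completely regular* if there are distinct linear forms $\chi_1,\dots,\chi_s$ on $\mathbb R^k$ and a continuous invariant splitting $\mathbb C^m=E_1(x)\oplus\dots\oplus E_s(x)$ into non-zero subspaces such that
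$$\log\|A(g,x)v\|=\chi_a(g)+o(|g|),$$
uniformly in $x\in\mathbb T^d$ and in unit vectors $v\in E_a(x)$.

The $\chi_a$ and $E_a$ are then the Lyapunov exponents and Oseledets spaces of the action. Moreover, the Oseledets splitting of each $A(g,\cdot)$ is dominated or trivial. The Lyapunov spectrum is *simple* if $s=m$.

For $\nu=(l,p)\in\mathbb Z^d\times\mathbb Z^k$, consider the vector of simultaneous small divisors
$$\theta(\nu)=(l\cdot\alpha_1-p_1,\dots,l\cdot\alpha_k-p_k)\in\mathbb R^k .$$
The action is minimal exactly when $\theta$ is injective on $\mathbb Z^{d+k}$.

**Definition 1.2.** We say that $\alpha$ has a *rank-one factor* if $\theta(\nu)\wedge\theta(\nu')=0$ for some linearly independent $\nu,\nu'\in\mathbb Z^{d+k}$. It is *pairwise Diophantine* if there are $c,\tau>0$ such that all linearly independent $\nu,\nu'\in\mathbb Z^{d+k}$ satisfy
$$\max_{i<j}|\theta_i(\nu)\theta_j(\nu')-\theta_j(\nu)\theta_i(\nu')|\ge c(|\nu||\nu'|)^{-\tau}.\tag{1}$$
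It has *no quadratic relations* if $\Lambda^2\theta\colon\Lambda^2\mathbb Z^{d+k}\to\Lambda^2\mathbb R^k$ is injective.

For $k\ge2$, almost every $\alpha$ is pairwise Diophantine and has no quadratic relations. So is every $\alpha$ whose entries are square roots of distinct primes. Related conditions on frequency modules appear in spectral theory; see Conditions A and C in [PS].

Our main result concerns (Q1).

**Theorem 1.1.** *If $\alpha$ is pairwise Diophantine, then every analytic cocycle over $\alpha$ is completely regular, and its Oseledets splitting is analytic.*

The algebraic content of the hypothesis is necessary.

**Theorem 1.2.** *If $\alpha$ is minimal and has a rank-one factor, then some analytic $SL(2,\mathbb R)$ cocycle over $\alpha$ is not completely regular.*

For minimal actions with algebraic entries these two theorems give an equivalence (see the appendix). The next result answers (Q2).

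**Theorem 1.3.** *Let $\alpha$ be pairwise Diophantine with no quadratic relations, and let $A$ be an analytic cocycle over $\alpha$.*

(a) *If the $A_i$ extend to invertible holomorphic matrices on $\{|\operatorname{Im}z|<h\}$, then for each $g$ the Lyapunov exponents of $A(g,\cdot+iy)$ are independent of $y$, for $|y|<h$.*

(b) *If the Lyapunov spectrum is simple, there is an analytic $B\colon\mathbb T^d\to GL(m,\mathbb C)$ such that all the matrices $B(x+\alpha_i)^{-1}A_i(x)B(x)$ are constant and diagonal.*

A cocycle is *almost reducible* if a sequence of holomorphic conjugates of it converges to a constant cocycle on a fixed complex neighbourhood of the torus. Our answer to (Q3) is the following.

**Theorem 1.4.** *Let $d=1$, and suppose that $1,\alpha_1,\dots,\alpha_k$ span a $\mathbb Q$-vector space of dimension at least three. Then every analytic cocycle over $\alpha$ is completely regular with analytic splitting, satisfies Theorem 1.3(a), and is almost reducible.*

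Together with Theorem 1.2, this settles (Q1) for all minimal actions on the circle. For $d\ge2$ we leave undecided the null set of actions that have no rank-one factor but violate (1).

Here is the idea behind Theorem 1.1. If $A_1$ is not uniform, then after rescaling it has a non-zero bounded orbit. The points where such orbits peak form a set which is small in the semialgebraic sense. Commutation forces this set to contain a codimension-one "wall" in a $\mathbb Z^k$-orbit, and (1) excludes such walls.

Section 2 proves the non-existence of walls. Section 3 contains the proofs of Theorems 1.1 and 1.2, and Section 4 those of Theorems 1.3 and 1.4. The appendix compares the arithmetic conditions.

## 2. Orbits in thin semialgebraic sets

In this section $\alpha$ is pairwise Diophantine. Taking for $\nu'$ a standard basis vector in (1), and decreasing $c$, we get Moser's simultaneous Diophantine condition:
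$$|\theta(\nu)|\ge c|\nu|^{-\tau}\quad(\nu\ne0),\qquad \max_i|e(l\cdot\alpha_i)-1|\ge c|l|^{-\tau}\quad(l\neq0).\tag{2}$$

Counting the visits of an orbit to a small semialgebraic set is a basic technique of localization theory; see [BGS], [B1], [B2] and [JLS]. We need a statement valid for all such sets under (1) alone.

**Definition 2.1.** A subset of $\mathbb R^e$ has *complexity at most $n$*, where $n\ge2$, if it is a Boolean combination of sign conditions on at most $n$ real polynomials of degree at most $n$. The complexity of a map is that of its graph. We write $\operatorname{Reg}f$ for the set of points near which $f$ is $C^1$.

We use the following standard facts, in which $C$ depends only on the number of variables (see [BPR], Chapters 5, 11 and 14).

- **(S1)** Boolean combinations of $n$ sets of complexity at most $n$, and projections of one such set, have complexity at most $n^C$. Hence a fixed first-order formula, such as the one defining $\operatorname{Reg}f$ or $\nabla f$, increases complexity at most polynomially.
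- **(S2)** A subset of $\mathbb R$ of complexity at most $n$ is a union of at most $n^C$ points and intervals. A subset of $\mathbb R^e\times\mathbb R$ of complexity at most $n$ with finite vertical fibres is a union of at most $n^C$ graphs of complexity at most $n^C$.
- **(S3)** A map of complexity at most $n$ has a right inverse on its image of complexity at most $n^C$.
- **(S4)** For a semialgebraic $f$ on $\mathbb R^e$, the complement of $\operatorname{Reg}f$ has dimension less than $e$.

Part (ii) of the next lemma is a case of Yomdin's quantitative Sard theorem [Y].

**Lemma 2.1.** *Let $f\colon\mathbb R^e\to\mathbb R$ have complexity at most $n$, let $D=[0,1)^e\cap\operatorname{Reg}f$, and let $a,b>0$. There is $C=C(e)$ such that:*

(i) *the set $\{u\in D:|f(u)|\le a,\ |\nabla f(u)|\ge b\}$ has measure at most $n^Ca/b$;*

(ii) *for every $\xi\in\mathbb R^e$, the set $\{f(u)-\xi\cdot u:u\in D,\ |\nabla f(u)-\xi|\le b\}$ is covered by $n^C$ intervals of length $b$.*

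*Proof.* Both claims are trivial for $e=0$. Otherwise, consider a line parallel to the $i$-th axis. Its points in $D$ with $|f|\le a$ and $\pm\partial_if\ge b$ form at most $n^C$ intervals, each of length at most $2a/b$. Fubini's theorem gives (i).

For (ii), use (S3) to choose, for each $s$ in the given set, a point $u(s)\in D$ with $f(u(s))-\xi\cdot u(s)=s$ and $|\nabla f(u(s))-\xi|\le b$. For all but finitely many $s$, differentiation gives $1\le eb|u'(s)|$. The set where $\pm u_i'\ge1/(eb)$ consists of at most $n^C$ intervals. Each has length at most $eb$, since $0\le u_i\le1$. The exceptional values of $s$ number at most $n^C$, by (S1) and (S2). ∎

For $v=(q,g)\in\mathbb Z^d\times\mathbb Z^k$ put $\beta(v)=q+\alpha g\in\mathbb R^d$. The following lemma is the only place where we need (1) rather than (2).

**Lemma 2.2.** *There is $T\ge1$ with the following property. For all large $r_0$ and every $\zeta\in\mathbb R^d$ with $|\zeta|\ge1$, the sets*
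$$Z(r)=\{v=(q,g)\in\mathbb Z^{d+k}:|g|\le r,\ |\beta(v)|\le2,\ |\zeta\cdot\beta(v)|\le r_0^{-T}\}$$
*satisfy $\#Z(r)\le r^{k-3/2}$ for some $r\in[r_0,r_0^T]$.*

*Proof.* Put $N=d+k$ and $T=Q^{N+1}$, where $Q\ge2$ will be chosen large. The constants $C$ below do not depend on $Q$, $\zeta$ or $r_0$.

The real spans of $Z(r_0^{Q^i})$, for $0\le i\le N+1$, form an increasing chain in $\mathbb R^N$, so two consecutive ones coincide. Thus there are $\rho\ge r_0$ and $r=\rho^Q\le r_0^T$ such that $Z(\rho)$ and $Z(r)$ have the same span $W$.

Choose a basis $(v_i)$ of $W$ in $Z(\rho)$. Its vectors have norm $O(\rho)$, and its Gram determinant is a positive integer. By Cramer's rule, $W^\perp$ is spanned by integer vectors of norm at most $\rho^C$. For the same reason, the orthogonal projection of any $\omega\in\mathbb R^N$ onto $W$ has norm at most $\rho^C\max_i|\omega\cdot v_i|$.

Extend $\theta$ linearly to $\mathbb R^N$ and take $\omega=(\zeta,\zeta\cdot\alpha_1,\dots,\zeta\cdot\alpha_k)$. Then $|\omega|\ge1$, $\theta(\omega)=0$ and $\omega\cdot v=\zeta\cdot\beta(v)$. Write $\omega=\omega_1+\omega_2$ with $\omega_1\in W$ and $\omega_2\in W^\perp$. We have $|\omega_1|\le\rho^{C-Q}$, and so, for large $Q$,
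$$|\omega_2|\ge\tfrac12,\qquad|\theta(\omega_2)|=|\theta(\omega_1)|\le\rho^{C-Q}.$$
In particular $W^\perp\ne0$. If $W^\perp$ were a line, (2) applied to an integer generator would give $|\theta(\omega_2)|\ge\rho^{-C}$. This is impossible for large $Q$.

Hence $W^\perp$ contains independent integer vectors $\nu,\nu'$ of norm at most $\rho^C$. If $\nu=(l,p)$ and $v=(q,g)\in Z(r)$, then
$$0=\nu\cdot v=l\cdot\beta(v)-\theta(\nu)\cdot g.$$
So $|\theta(\nu)\cdot g|\le\rho^C$, and likewise $|\theta(\nu')\cdot g|\le\rho^C$. Choose $i,j$ realizing the maximum in (1). The corresponding minor has modulus at least $\rho^{-C}$. Once the other $k-2$ coordinates of $g$ are fixed, there are therefore at most $\rho^C$ choices for $(g_i,g_j)$. Each $g$ allows at most $5^d$ values of $q$. We conclude that $\#Z(r)\le\rho^Cr^{k-2}$, and it suffices to take $Q\ge2C$. ∎

**Definition 2.2.** Identify $\mathbb T^d$ with $[0,1)^d$. A set $K\subset\mathbb T^d$ is *thin* if there is $\sigma>0$ such that, for all large $n$, $K$ is contained in a subset of $[0,1)^d$ of complexity at most $n$ and measure at most $\exp(-n^\sigma)$.

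A set $K$ *has walls in* $K'\supset K$ if there is $c_0>0$ such that
$$\#\{g\in\mathbb Z^k:|g|\le r,\ x+\alpha g\in K'\}\ge c_0r^{k-1}\qquad\text{for all }x\in K,\ r\ge1.$$

Allowing complexity $n^C$, for a fixed $C$, gives the same notion of thinness. The torus $\mathbb T^0$ is a point of measure one, so its only thin subset is empty.

Let $\pi\colon\mathbb T^d\to\mathbb T^{d-1}$ forget the last coordinate. The key step is that walls force thinness to survive projection.

**Proposition 2.3.** *Let $d\ge1$. If $K$ has walls in a thin set $K'$, then $\pi(K)$ is thin.*

*Proof.* Let $n$ be large and $\eta=\exp(-n^\sigma/4)$. Choose $B\supset K'$ of complexity at most $n$ and measure at most $\eta^4$. Write points as $(u,t)$ with $u\in I=[0,1)^{d-1}$, and accordingly $\beta=(\beta',\beta'')$.

Let $E_0$ be the set of $u\in I$ whose fibre $B_u$ contains a closed interval of length $\eta^2$. It has measure at most $\eta^2$. By (S1) and (S2), there are at most $n^C$ functions $f_a$, of complexity at most $n^C$, whose values at $u$ include all boundary points of $B_u$. Extend them by zero to $\mathbb R^{d-1}$. Then
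$$(u,t)\in B,\ u\notin E_0\quad\Longrightarrow\quad|t-f_a(u)|\le\eta^2\ \text{ for some }a.\tag{3}$$
By Lemma 2.1(ii), there is $C_1=C_1(d)$ such that, for every $\xi$, the set
$$J(\xi)=\bigcup_a\{f_a(u)-\xi\cdot u:u\in I\cap\operatorname{Reg}f_a,\ |\nabla f_a(u)-\xi|\le\eta\}$$
is covered by $n^{C_1}$ intervals of length $\eta$.

Put $r_0=n^{2C_1+2}$ and $V=\{v=(q,g)\in\mathbb Z^{d+k}:|g|\le r_0^T,\ |\beta(v)|\le1\}$. For $v\in V$ and all $a,b$, define
$$h_{v,a,b}(u)=f_a(u+\beta'(v))-\beta''(v)-f_b(u).$$
Let $E$ be the set of $u\in I$ such that, for some $v\in V$ and some $a,b$, one of the following holds:

- $u+\beta'(v)$ belongs to $E_0$ or does not belong to $\operatorname{Reg}f_a$;
- $u\in\operatorname{Reg}h_{v,a,b}$, $|h_{v,a,b}(u)|\le2\eta^2$ and $|\nabla h_{v,a,b}(u)|\ge\eta$.

The number of triples $(v,a,b)$ is polynomial in $n$. By (S1), (S4) and Lemma 2.1(i), $E$ has complexity at most $n^{C'}$ and measure at most $n^{C'}\eta$, with $C'$ independent of $n$. It is therefore enough to show that $\pi(K)\subset E$ for all large $n$.

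Suppose that $x=(u,t)\in K$ and $u\notin E$. Since $0\in V$, (3) gives an index $b$ with $|t-f_b(u)|\le\eta^2$, and $u\in\operatorname{Reg}f_b$. Set
$$\xi=\nabla f_b(u),\qquad\zeta=(-\xi,1).$$

Let $v\in V$ satisfy $x+\beta(v)\in B$. By (3), there is $a$ such that
$$|t+\beta''(v)-f_a(u+\beta'(v))|\le\eta^2.$$
Then $|h_{v,a,b}(u)|\le2\eta^2$. Since $u\notin E$, this forces
$$|\nabla f_a(u+\beta'(v))-\xi|=|\nabla h_{v,a,b}(u)|<\eta.$$
It follows that $\zeta\cdot(x+\beta(v))$ is within $\eta^2$ of $J(\xi)$. So, for all such $v$, the numbers $\zeta\cdot\beta(v)$ lie in a union of $n^{C_1}$ intervals of length $3\eta$.

Let $r\in[r_0,r_0^T]$ be given by Lemma 2.2 for this $\zeta$. By the wall property, at least $c_0(r/2)^{k-1}$ of these $v$ have $|g|\le r/2$. At least a fraction $n^{-C_1}$ of them correspond to the same interval. Their differences with any one of them belong to $Z(r)$, because $3\eta\le r_0^{-T}$. Hence
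$$c_0(r/2)^{k-1}n^{-C_1}\le r^{k-3/2}.$$
Since $r^{1/2}\ge n^{C_1+1}$, this fails for all $n$ above a threshold independent of $x$. ∎

**Theorem 2.4.** *Let $K_0\subset K_1\subset\dots\subset K_d\subset\mathbb T^d$. If $K_d$ is thin and $K_i$ has walls in $K_{i+1}$ for every $i<d$, then $K_0$ is empty.*

*Proof.* Condition (1) passes to the projected action on $\mathbb T^{d-1}$, by restriction to those $\nu$ with $l_d=0$. The wall property also passes to projections. By Proposition 2.3 and induction on $j$, the projection of $K_{d-j}$ to $\mathbb T^{d-j}$ is thin. Take $j=d$. ∎

## 3. Complete regularity under the pairwise Diophantine condition

We now apply Theorem 2.4 to cocycles. The first ingredient is a large deviation estimate of the kind proved in [B1] and [DK2]. We include a proof because $\alpha_1$ alone need not be Diophantine, or even minimal. As in [Mo] and [R], each Fourier mode is handled with the generator whose divisor is largest.

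**Lemma 3.1.** *Assume (2), let $A$ be an analytic cocycle over $\alpha$, and put*
$$S=\lim_{n\to\infty}\frac1n\log\max_x\|A(ne_1,x)\|.$$
*For every $\delta>0$ there are $C,\sigma>0$ such that, for all large $n$, every translate of*
$$\{x\in\mathbb T^d:\|A(ne_1,x)\|\le e^{n(S-\delta)}\}$$
*is contained in a subset of $[0,1)^d$ of complexity at most $n^C$ and measure at most $\exp(-n^\sigma)$.*

*Proof.* Fix an integer $M>d+\tau$ and put $\rho=n^{-1/(4M)}$. We first show that $\{\alpha g:|g|\le\sqrt n\}$ is $\rho$-dense.

Let $\varphi\ge0$ be a smooth function of integral one, supported in a ball of radius $\rho$, with $|\hat\varphi(l)|\le C(\rho|l|)^{-M}$. The average of $e(l\cdot\alpha g)$ over $0\le g_i\le\sqrt n$ is a product of $k$ averages of geometric sequences. Using the one with the largest divisor, (2) bounds it by $C|l|^\tau/\sqrt n$. So, for every $x$, the average of $\varphi(x+\alpha g)$ is $1+O(\rho^{-M}n^{-1/2})>0$. This proves the density.

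The function $u_n(z)=\log\|A(ne_1,z)\|$ is plurisubharmonic and $O(n)$ on a fixed tube around $\mathbb T^d$. Let $U_n$ be its maximum on $\mathbb T^d$. Subadditivity gives $U_n\ge nS$, and the three lines theorem gives
$$u_n(x+iy)\le U_n+Cn|y|.$$
Commutation gives
$$A(ne_1,x+\alpha g)=A(g,x+n\alpha_1)A(ne_1,x)A(g,x)^{-1},\tag{4}$$
so $|u_n(x+\alpha g)-u_n(x)|\le C|g|$ for real $x$.

Apply this at a maximum point of $u_n$, and note that $\sqrt n\le n\rho$. We obtain a cover of $\mathbb T^d$ by $O(\rho^{-d})$ balls of radius $2\rho$ whose centres $x_0$ satisfy $u_n(x_0)\ge U_n-C_2n\rho$. Increasing $C_2$, we may also assume that $u_n\le U_n+C_2n\rho$ on $\{|\operatorname{Im}z|\le4\rho\}$.

For a real unit vector $w$, the function
$$\psi(t)=\frac{u_n(x_0+2\rho tw)-U_n-C_2n\rho}{2C_2n\rho}$$
is subharmonic and non-positive on the complex disc $|t|<2$, and $\psi(0)\ge-1$. For any such function, Cartan's estimate ([L], Lecture 11) says that $\{t\in[0,1]:\psi(t)\le-s\}$ has measure at most $Ce^{-cs}$, with absolute constants. Integrating in polar coordinates and summing over the balls, we get
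$$\operatorname{meas}\{x:u_n(x)\le n(S-\delta/2)\}\le Ce^{-c\delta/\rho}.\tag{5}$$

Finally, let $F$ be a real translate of $e^{-nS}A(ne_1,\cdot)$. It is holomorphic and bounded by $e^{Cn}$ on a fixed complex neighbourhood of $[0,1]^d$. Truncating its Chebyshev expansion gives a polynomial matrix $P$ of degree $O(n)$ with $\|F-P\|\le e^{-\delta n}$ on $[0,1]^d$. The set $\{x\in[0,1)^d:\|P(x)\|\le2e^{-\delta n}\}$ has complexity at most $n^C$. It contains $\{\|F\|\le e^{-\delta n}\}$ and is contained in $\{\|F\|\le e^{-\delta n/2}\}$, whose measure is bounded by (5). ∎

For an analytic cocycle $A$ and $0\le j\le m$, put
$$S_j=\lim_{n\to\infty}\frac1n\log\max_x\|\Lambda^jA(ne_1,x)\|,\qquad\Sigma_1=\{S_j-S_{j-1}:1\le j\le m\}.$$
For $\kappa>0$, let $K(\kappa)$ be the set of $x\in\mathbb T^d$ for which some unit vector $v$ satisfies
$$\|A(ne_1,x)v\|\le e^{\kappa|n|}\quad\text{for all }n\in\mathbb Z.\tag{6}$$
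These sets play the role of the critical sets of [PR].

**Lemma 3.2.** *Assume (2). If $0<\kappa<\kappa_*:=\operatorname{dist}(0,\Sigma_1)$, then $K(\kappa)$ is thin.*

*Proof.* Choose $j$ with $S_j$ maximal, so that $S_{j\pm1}\le S_j-\kappa_*$. Terms with index $-1$ or $m+1$ are to be omitted.

Let $x,v$ satisfy (6), and put $F=A(ne_1,x-n\alpha_1)$ and $G=A(ne_1,x)$ for $n\ge1$. Then $\|F^{-1}v\|\le e^{\kappa n}$ and $\|Gv\|\le e^{\kappa n}$. For a unit vector $\omega\in\Lambda^j\mathbb C^m$, write
$$(\Lambda^jF)\omega=v\wedge a+b,\qquad a\in\Lambda^{j-1}(v^\perp),\quad b\in\Lambda^j(v^\perp).$$
We have $\|a\|\le\|\Lambda^jF\|$ and
$$\|b\|=\|v\wedge(\Lambda^jF)\omega\|=\|(\Lambda^{j+1}F)(F^{-1}v\wedge\omega)\|\le e^{\kappa n}\|\Lambda^{j+1}F\|.$$
Applying $\Lambda^jG$, we obtain, uniformly in $x\in K(\kappa)$,
$$\|\Lambda^j(GF)\|\le e^{\kappa n}\big(\|\Lambda^{j-1}G\|\|\Lambda^jF\|+\|\Lambda^jG\|\|\Lambda^{j+1}F\|\big)\le e^{n(2S_j-\kappa_*+\kappa+o(1))}.$$
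Since $GF=A(2ne_1,x-n\alpha_1)$, the assertion follows from Lemma 3.1 for the cocycle $\Lambda^jA$, with $\delta=(\kappa_*-\kappa)/4$. ∎

**Lemma 3.3.** *If $0<\kappa<\kappa'$, then $K(\kappa)$ has walls in $K(\kappa')$.*

*Proof.* Let $x,v$ satisfy (6), let $g'\in\{0\}\times\mathbb Z^{k-1}$, and put $w_n=A(g'+ne_1,x)v$. By commutation,
$$\|w_n\|\le e^{C|g'|+\kappa|n|},\qquad\|w_0\|\ge e^{-C|g'|}.$$
So $e^{-\kappa'|n|}\|w_n\|$ attains its maximum at some $n_0$ with $|n_0|\le2C|g'|/(\kappa'-\kappa)$. Maximality gives $\|w_{n_0+n}\|\le e^{\kappa'|n|}\|w_{n_0}\|$ for all $n$. Hence $x+\alpha(g'+n_0e_1)\in K(\kappa')$. Different vectors $g'$ give different elements $g'+n_0e_1$, of norm $O(|g'|)$ uniformly in $x$. ∎

A cocycle over a single translation has an *exponential dichotomy* if there is a continuous invariant splitting $E^s\oplus E^u$ such that $E^s$ contracts uniformly exponentially in forward time and $E^u$ does so in backward time. Either summand may be zero. We recall two facts.

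**(E1)** A continuous cocycle over a torus translation has an exponential dichotomy if it has no non-zero orbit bounded in both time directions. This is the theorem of Sacker–Sell and Selgrade [SS], [Se], valid over any compact chain recurrent base.

**(E2)** An exponential dichotomy of an analytic cocycle $A$ persists for $A(\cdot+iy)$ with $y$ small, and its projections are holomorphic in $x+iy$ (compare [JS]). Indeed, a dichotomy exists exactly when the operator induced on continuous sections has no spectrum on the unit circle, and its projections are then the Riesz projections [CL]. The operator induced by $A(\cdot+w)$ is holomorphic in $w\in\mathbb C^d$, and by uniqueness its projections at $x$ depend only on $x+w$.

**Lemma 3.4.** *Let $A$ be an analytic cocycle over any $\alpha$. Suppose that for each $i$ there is a finite set $\Sigma_i$ such that $e^{-\lambda}A_i$ has an exponential dichotomy for all real $\lambda\notin\Sigma_i$. Then $A$ is completely regular, with analytic splitting.*

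*Proof.* The stable and unstable spaces of $e^{-\lambda}A_i$ consist of the vectors with bounded forward and backward orbit, respectively. They are monotone in $\lambda$ and locally constant outside $\Sigma_i$. By (4), with $e_i$ in place of $e_1$, they are invariant under the whole cocycle.

Let $P^i_\lambda$ be the stable projection. For $\mu\in\Sigma_i$ and small $\varepsilon>0$, set $\Pi^i_\mu=P^i_{\mu+\varepsilon}-P^i_{\mu-\varepsilon}$. These are complementary invariant projections, independent of $\varepsilon$ and analytic by (E2). Since $\varepsilon$ is arbitrary, unit vectors in the range of $\Pi^i_\mu$ satisfy $\log\|A(ne_i,x)v\|=\mu n+o(|n|)$ uniformly.

Each $\Pi^i_\mu$ is bounded and intertwines $A_j$. It therefore preserves the stable and unstable spaces of $e^{-\lambda}A_j$, and so commutes with every $\Pi^j_{\mu'}$. The ranges of the non-zero products $\Pi^1_{\mu_1}\cdots\Pi^k_{\mu_k}$ give the required splitting, with exponents $\chi(g)=\sum\mu_ig_i$. ∎

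We can now prove Theorem 1.1, which we restate.

**Theorem 3.5.** *If $\alpha$ is pairwise Diophantine, then every analytic cocycle over $\alpha$ is completely regular, with analytic splitting.*

*Proof.* By Lemma 3.4 and symmetry, it is enough to show that $e^{-\lambda}A_1$ has an exponential dichotomy for $\lambda\notin\Sigma_1$. Replacing $A(g,x)$ by $e^{-\lambda g_1}A(g,x)$, we may assume $\lambda=0$. Then $\kappa_*=\operatorname{dist}(0,\Sigma_1)>0$.

Choose $0<\kappa_0<\dots<\kappa_d<\kappa_*$. By Lemmas 3.2 and 3.3, the sets $K(\kappa_i)$ satisfy the hypotheses of Theorem 2.4. Hence $K(\kappa_0)$ is empty.

If $w_n=A(ne_1,x)v$ were a non-zero bounded orbit, then $e^{-\kappa_0|n|}\|w_n\|$ would attain its maximum at some $n_0$, and $x+n_0\alpha_1$ would belong to $K(\kappa_0)$. So there is no such orbit, and (E1) applies. ∎

For the converse we use the *suspension* of $\alpha$. This is the action of $t\in\mathbb R^k$ on $\mathbb T^{d+k}$ by translation by $Xt=\sum t_iX_i$, where $X_i=(\alpha_i,-e_i)$. The subgroup $\mathbb Z^k$ acts on $\mathbb T^d\times\{0\}$ by $\alpha$, and $\nu\cdot X_i=\theta_i(\nu)$. The next result is Theorem 1.2.

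**Theorem 3.6.** *If $\alpha$ is minimal and has a rank-one factor, then some analytic $SL(2,\mathbb R)$ cocycle over $\alpha$ is not completely regular.*

*Proof.* Let $\nu,\nu'$ be independent with $\theta(\nu)\wedge\theta(\nu')=0$. By minimality, $\theta(\nu)\ne0$ and $\theta(\nu')=\omega\theta(\nu)$ with $\omega$ irrational. The surjective homomorphism $p=(\nu,\nu')\colon\mathbb T^{d+k}\to\mathbb T^2$ satisfies
$$p(w+Xt)=p(w)+(\theta(\nu)\cdot t)(1,\omega).$$

Over the rotation by $\omega$, consider the almost Mathieu cocycle
$$H(x)=\begin{pmatrix}E-4\cos2\pi x&-1\\1&0\end{pmatrix},$$
with $E$ in the spectrum of the associated operator. Its Lyapunov exponent is at least $\log2$ by [H], and it is not uniformly hyperbolic by Johnson's theorem. Uniform exponential growth of the iterates $H_n$ would imply uniform hyperbolicity (see [Z] for these last two facts). So $\frac1n\log\|H_n\|$ does not converge uniformly.

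Since $H$ is homotopic to a constant, the $SL(2,\mathbb R)$-bundle over $\mathbb T^2$ obtained by suspending it is trivial. It is analytically trivial, because continuous sections can be approximated by analytic ones [G]. We thus get an analytic cocycle $\Phi$ over the linear flow $(1,\omega)$ whose return cocycle on $\{0\}\times\mathbb T$ is conjugate to $H$. Define
$$A(g,x)=\Phi(\theta(\nu)\cdot g,\ p(x,0)).$$

Suppose that $A$ is completely regular. For $t\in\mathbb R^k$ and $w\in\mathbb T^{d+k}$, the matrix $\Phi(\theta(\nu)\cdot t,p(w))$ agrees, up to uniformly bounded factors, with some $A(g,x)$ with $|g-t|\le2$. The logarithm of its norm is then $\max_a\chi_a(t)+o(|t|)$, uniformly in $w$. Hence $\frac1n\log\|H_n\|$ converges uniformly, a contradiction. ∎

## 4. Reducibility

In this section we pass from regularity to normal forms. The first step removes a topological obstruction, by the argument of Bott's vanishing theorem.

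**Lemma 4.1.** *Suppose that $\alpha$ has no quadratic relations. Let $\mathcal L$ be an analytic line subbundle invariant under an analytic cocycle $A$. Then $\mathcal L$ has a nowhere zero analytic section $s$ such that*
$$A(g,x)s(x)=e^{b(g,x)}s(x+\alpha g),$$
*where each $b(g,\cdot)$ is an analytic function on $\mathbb T^d$.*

*Proof.* The identifications $(t+g,x,v)\sim(t,x+\alpha g,A(g,x)v)$ on $\mathbb R^k\times\mathcal L$ define a line bundle $\tilde{\mathcal L}$ over $\mathbb T^{d+k}$. The derivatives $\partial/\partial t_i$ give a flat partial connection along the vectors $X_i$. Extend it to a connection. Its curvature vanishes on each pair $(X_i,X_j)$, and so does the average of the curvature over all translations.

Up to a constant factor, this average is the constant form $\gamma\in\Lambda^2\mathbb Z^{d+k}$ representing $c_1(\tilde{\mathcal L})$. The numbers $\gamma(X_i,X_j)$ are the components of $\Lambda^2\theta(\gamma)$, so $\gamma=0$. Since the cohomology of a torus is torsion free, $\tilde{\mathcal L}$ is topologically trivial.

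A trivialization gives non-zero vectors $\tilde s(t,x)\in\mathcal L(x)$, depending continuously on $(t,x)$, with $A(g,x)\tilde s(0,x)=\tilde s(-g,x+\alpha g)$. The multiplier of $A(g,\cdot)$ in the frame $\tilde s(0,\cdot)$ is homotopic to $1$ through the ratios
$$\tilde s(-rg,x+\alpha g)/\tilde s(0,x+\alpha g),\qquad0\le r\le1.$$
Let $s$ be the orthogonal projection onto $\mathcal L$ of a trigonometric polynomial uniformly close to $\tilde s(0,\cdot)$. Its multipliers are analytic and still null-homotopic, so they have analytic logarithms. ∎

Suppose that $A$ extends holomorphically and invertibly to $\{|\operatorname{Im}z|<h\}$. For fixed $g$, the sum of the $j$ largest exponents of $A(g,\cdot+iy)$ is
$$L^j(y)=\lim_{n\to\infty}\frac1n\int_{\mathbb T^d}\log\|\Lambda^jA(ng,x+iy)\|\,dx .$$
By plurisubharmonicity, $L^j$ is convex, hence continuous, on $\{|y|<h\}$. Put $L_j=L^j-L^{j-1}$.

**Proposition 4.2.** *Suppose that $\alpha$ has no quadratic relations. Assume that, for a dense set of $y$, the cocycle $e^{-\lambda}A(g,\cdot+iy)$ has an exponential dichotomy whenever $\lambda\notin\{L_1(y),\dots,L_m(y)\}$. Then all the functions $L^j$ are constant.*

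*Proof.* The set of indices $j$ with $L_j(y)>L_{j+1}(y)$ is locally constant on an open dense set of $y$. Take $y_0$ in this open set and in the dense set of the statement. Let $j$ be one of these indices, or $j=m$.

The corresponding unstable bundle $E^u$ has rank $j$, is invariant under the whole cocycle, and is holomorphic near $\mathbb T^d+iy_0$ by (E2). Apply Lemma 4.1 to $\Lambda^jE^u$ over $\mathbb T^d+iy_0$, and extend $s$ and $b$ holomorphically. For $y$ near $y_0$ we get
$$L^j(y)=\operatorname{Re}\int_{\mathbb T^d}b(g,x+iy)\,dx,$$
which is independent of $y$ by Cauchy's theorem.

The remaining $L^j$ are obtained from these and from $L^0=0$ by linear interpolation in $j$, so they too are constant near $y_0$. A convex function attains its minimum at any point near which it is constant. The points $y_0$ are dense, so each $L^j$ is constant. ∎

We now obtain Theorem 1.3.

**Theorem 4.3.** *Let $\alpha$ be pairwise Diophantine with no quadratic relations, and let $A$ be an analytic cocycle over $\alpha$. Then the exponents of each $A(g,\cdot+iy)$ are independent of $y$. If the Lyapunov spectrum is simple, $A$ is analytically conjugate to a constant diagonal cocycle.*

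*Proof.* Theorem 3.5 applies to $A(\cdot,\cdot+iy)$ for every $y$, so the first assertion follows from Proposition 4.2.

If the spectrum is simple, each $E_a$ is an invariant analytic line bundle. Take $s$ and $b_i=b(e_i,\cdot)$ from Lemma 4.1. The function
$$b_i(x+\alpha_j)+b_j(x)-b_j(x+\alpha_i)-b_i(x)$$
takes values in $2\pi i\mathbb Z$ and has mean zero, so it vanishes. Thus
$$\hat b_i(l)(e(l\cdot\alpha_j)-1)=\hat b_j(l)(e(l\cdot\alpha_i)-1).$$
For $l\neq0$, choose $i$ maximizing $|e(l\cdot\alpha_i)-1|$ and set $\hat\varphi(l)=\hat b_i(l)/(e(l\cdot\alpha_i)-1)$. Set $\hat\varphi(0)=0$. By (2), $\varphi$ is analytic, and
$$b_j(x)=\hat b_j(0)+\varphi(x+\alpha_j)-\varphi(x)\qquad\text{for every }j.$$
The section $e^\varphi s$ therefore has constant multipliers. These sections, one for each $E_a$, are the columns of the conjugacy. ∎

In continuous time this gives a theorem of Floquet type for Pfaffian systems.

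**Corollary 4.4.** *Let $\Omega_1,\dots,\Omega_k\in\mathbb R^N$ be linearly independent, with $N>k$, and put $\Omega t=\sum t_i\Omega_i$. Suppose that $\theta(\nu)=(\nu\cdot\Omega_i)_i$ satisfies (1) on $\mathbb Z^N$. Let $M_1,\dots,M_k$ be analytic $m\times m$ matrices on $\mathbb T^N$ such that*
$$\partial Y/\partial t_i=M_i(w+\Omega t)Y,\qquad i=1,\dots,k,$$
*is completely integrable for every $w$. Then, for every $w$, the solution space is a direct sum of subspaces whose non-zero elements satisfy $\log\|Y(t)\|=\chi_a(t)+o(|t|)$, with distinct linear forms $\chi_a$ independent of $w$.*

*If there are $m$ such forms and $\Lambda^2\theta$ is injective on $\Lambda^2\mathbb Z^N$, then the system has a fundamental matrix $B(w+\Omega t)\exp(\sum t_iD_i)$, with $B$ analytic on $\mathbb T^N$ and the $D_i$ constant and diagonal.*

*Proof.* After a permutation of the coordinates and a linear change of $t$, which preserve the hypotheses, we have $\Omega_i=X_i$ for some $\alpha$. Let $\Phi(t,w)$ be the fundamental matrix with $\Phi(0,w)=I$. The first assertion follows from Theorem 3.5 for $A(g,x)=\Phi(g,(x,0))$.

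For the second, take the conjugacy $B(x)$ of Theorem 4.3, write the resulting constant matrices as $e^{D_i}$, and set
$$B((x,0)+Xt)=\Phi(t,(x,0))B(x)\exp\big(-\textstyle\sum t_iD_i\big).$$
The right-hand side takes the same value at $(t+g,x)$ and at $(t,x+\alpha g)$. It therefore defines an analytic function on $\mathbb T^N$ with the required property. ∎

**Remark 4.5.** Simplicity of the spectrum cannot be omitted. For minimal $\alpha$, the characters $g\mapsto e(l\cdot\alpha g)$ form a subgroup of $\mathbb T^k$ without isolated points. Choose $l_n$ whose characters $\psi_n$ satisfy
$$0<\operatorname{dist}(\psi_{n+1},\psi_n)\le\min\{e^{-|l_n|^2},\tfrac13\operatorname{dist}(\psi_n,\psi_{n-1})\}.$$
They are distinct, and converge to a character $\psi$ different from all of them. Then
$$A(g,x)=\begin{pmatrix}\psi(g)&b(g,x)\\0&1\end{pmatrix},\qquad b(g,x)=\sum_n(\psi_n(g)-\psi(g))e(l_n\cdot x),$$
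is an analytic cocycle of growth $o(|g|)$. It is unbounded, by Parseval's identity, because each $|\psi_n(g)-\psi(g)|^2$ has mean $2$ over $g$. So some generator has unbounded, sublinear iterates, which is impossible for a cocycle conjugate to a constant.

We finish with Theorem 1.4. For an analytic cocycle over an irrational rotation of the circle we use the following results.

- The functions $L^j$ are locally affine outside a discrete set. If $L_j(y)>L_{j+1}(y)$ and $L^j$ is affine near $y$, then the cocycle at height $y$ has a dominated splitting whose dominating bundle has rank $j$ ([AJS], Theorems 1.2 and 1.3).
- On a continuous invariant subbundle, the top exponent bounds the growth rate uniformly in $x$ [F]. Applied to the cocycle and its inverse, this turns the splitting above into an exponential dichotomy for every $\lambda\in(L_{j+1},L_j)$. It also gives the trivial dichotomies for $\lambda>L_1$ and $\lambda<L_m$.

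The last part of the proof adapts to $\mathbb Z^k$ the averaged Hermitian metrics used in [IM] for a single cocycle. We claim no novelty for that method.

**Theorem 4.6.** *Let $d=1$, and suppose that $1,\alpha_1,\dots,\alpha_k$ span a $\mathbb Q$-vector space of dimension at least three. Then every analytic cocycle over $\alpha$ is completely regular with analytic splitting, has exponents independent of $y$, and is almost reducible.*

*Proof.* By Proposition A.1(iii), $\alpha$ has no quadratic relations. Changing the basis of $\mathbb Z^k$, we may assume that every $\alpha_i$ is irrational.

The results just quoted verify the hypothesis of Proposition 4.2 for each $g=e_i$. The corresponding functions $L^j$ are thus constant, and the same results now give the dichotomies at every height. By Lemma 3.4, the cocycle is completely regular at every height, with analytic splitting. Proposition 4.2 then applies to all $g$.

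By (E2), the bundles $E_a$ extend holomorphically to a neighbourhood of a closed strip $|\operatorname{Im}z|\le h'$. They have holomorphic $1$-periodic frames, since vector bundles on an annulus are trivial. It is enough to prove almost reducibility for the matrix $N(g,z)$ of $e^{-\chi_a(g)}A(g,z)|_{E_a}$ in such a frame.

All exponents of $N$ vanish at every height. Subadditivity and compactness give $\|N(g,z)\|\le e^{o(|g|)}$ uniformly on the closed strip. So, for $\varepsilon>0$, the series
$$Q(z)=\sum_{g\in\mathbb Z^k}e^{-2\varepsilon|g|}N(g,z)^*N(g,z)$$
is bounded, periodic and at least $I$. It satisfies
$$e^{-2\varepsilon}Q(z)\le N_i(z)^*Q(z+\alpha_i)N_i(z)\le e^{2\varepsilon}Q(z).$$

The Wiener–Masani theorem [WM], transferred from the disc to the strip, gives a holomorphic matrix $B$, bounded with bounded inverse, such that $B^*B=Q$ almost everywhere on the boundary. It is unique up to a constant unitary left factor, so $B(z+1)=U_\varepsilon B(z)$ with $U_\varepsilon$ unitary. By the maximum principle, the matrices
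$$N_i^\varepsilon(z)=B(z+\alpha_i)N_i(z)B(z)^{-1}$$
and their inverses have norm at most $e^\varepsilon$.

Along a sequence $\varepsilon\to0$, we may assume that $U_\varepsilon\to U$ and that each $N_i^\varepsilon$ converges locally uniformly. Its limit is holomorphic and unitary, hence a constant $V_i$. Since $N_i^\varepsilon(z+1)=U_\varepsilon N_i^\varepsilon(z)U_\varepsilon^{-1}$, each $V_i$ commutes with $U$.

Take a branch of the logarithm holomorphic near the spectrum of $U$. The matrices $e^{-z\log U_\varepsilon}B(z)$ are $1$-periodic. They conjugate $N_i$ to matrices converging, uniformly on smaller strips, to the constant $e^{-\alpha_i\log U}V_i$. ∎

## Appendix: Comparison of the arithmetic conditions

Both condition (1) and the absence of quadratic relations exclude rank-one factors. We prove here the other assertions used above.

**Proposition A.1.** *Let $k\ge2$.*

(i) *Almost every $\alpha$ is pairwise Diophantine and has no quadratic relations.*

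(ii) *If $\alpha$ has algebraic entries, it is pairwise Diophantine if and only if it has no rank-one factor.*

(iii) *For $d=1$ the following are equivalent: $\alpha$ has no rank-one factor; $\alpha$ has no quadratic relations; the numbers $1,\alpha_1,\dots,\alpha_k$ span a $\mathbb Q$-vector space of dimension at least three.*

*Proof.* Regard $\gamma\in\Lambda^2\mathbb Z^{d+k}$ as a skew-symmetric integer matrix. For $i<j$, the components of $\Lambda^2\theta(\gamma)$ are
$$\gamma(X_i,X_j)=\sum_{a,b\le d}\gamma_{ab}\alpha_{ia}\alpha_{jb}-\sum_{a\le d}\gamma_{a,d+j}\alpha_{ia}-\sum_{b\le d}\gamma_{d+i,b}\alpha_{jb}+\gamma_{d+i,d+j}.\tag{7}$$

(i) If $\gamma\ne0$, one of the expressions (7) is a non-zero integer polynomial of degree at most two in $\alpha$. By the Remez inequality, the subset of a fixed box where its modulus is at most $\varepsilon$ has measure $O(\varepsilon^{1/2})$, uniformly in $\gamma$. For large $\tau$, the Borel–Cantelli lemma shows that almost every $\alpha$ satisfies $|\Lambda^2\theta(\gamma)|\ge c(\alpha)|\gamma|^{-\tau}$ for all $\gamma\neq0$. Both properties follow.

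(ii) By Liouville's inequality, a non-zero integer combination of finitely many fixed algebraic numbers is bounded below by a negative power of its height. Apply this to (7) with $\gamma=\nu\wedge\nu'$.

(iii) For $d=1$ the vectors $X_i$ span a hyperplane. A non-zero integer $2$-form vanishing on a hyperplane has rank two, so it is proportional to some $\nu\wedge\nu'$ with $\nu,\nu'$ integer. This proves that the first two properties are equivalent.

A pair $\nu,\nu'$ giving a rank-one factor cannot lie in $\{l=0\}$. We may therefore replace it by a pair $(l,p')$, $(0,p)$ with $l\ne0$ and $p\ne0$. The condition then reads $l\alpha-p'\in\mathbb Rp$. So a rank-one factor exists exactly when $\alpha\in\mathbb Q^k+\mathbb Rp$ for some non-zero $p\in\mathbb Z^k$, that is, when the dimension in the statement is at most two. ∎

If the entries of $\alpha$ are square roots of distinct primes, the monomials in each expression (7) are linearly independent over $\mathbb Q$. Such an $\alpha$ has no quadratic relations, and it is pairwise Diophantine by (ii). Combining (ii) and (iii) with Theorems 1.1, 1.2 and 1.4, we obtain the following equivalence.

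**Corollary A.2.** *Let $\alpha$ be minimal, and suppose that $d=1$ or that $\alpha$ has algebraic entries. Then all analytic cocycles over $\alpha$ are completely regular if and only if $\alpha$ has no rank-one factor.*
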